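# Stationarity, mixing and memory of FIGARCH and ARCH(∞) processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for the FIGARCH equation with positive intercept to have a strictly stationary solution. A solution always exists when $d\ge 1/2$. For FIGARCH$(0,d,0)$ it exists exactly when $d$ exceeds a critical value $d_c<1/2$. For ARCH(∞) models with power-law coefficients, we locate the stationarity threshold and determine the exact exponents of the $\alpha$-, $\beta$- and 2-mixing coefficients. For smooth innovations, a stationary FIGARCH process has long memory, is mixing at rate $k^{1/2-d+o(1)}$ if $d>1/2$, and is not strongly mixing if $d<1/2$.

## 1. Introduction

Let $(Z_t)_{t\in\mathbb Z}$ be i.i.d., positive and non-constant, with $EZ=1$. The ARCH(∞) equation for the squared return $X_t$ and its conditional mean $V_t$ is
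$$X_t=Z_tV_t,\qquad V_t=a_0+\sum_{j\ge1}a_jX_{t-j}.\tag{1}$$
Gaussian innovations correspond to $Z\sim\chi_1^2$. Throughout, $a_0>0$, and we rescale so that $a_0=1$. We assume
$$a_j\ge0,\qquad a_j\asymp j^{-\delta}\quad(j\to\infty),\qquad\delta>1.$$
"Stationary" means strictly stationary, and solutions are nonnegative.

Put $A=\sum_{j\ge1}a_j$. The model is *integrated* if $A=1$, and we then write $\delta=1+d$. The FIGARCH models of Baillie, Bollerslev and Mikkelsen [1] are of this type. The basic one, FIGARCH$(0,d,0)$, has $\sum_{j\ge1}a_jz^j=1-(1-z)^d$ with $0<d<1$.

Let $\alpha(k)$ be the supremum of $|P(\mathcal A\cap\mathcal B)-P(\mathcal A)P(\mathcal B)|$ over $\mathcal A\in\sigma(X_t:t\ge k)$ and $\mathcal B\in\sigma(X_s:s\le0)$. The 2-mixing coefficient $\tilde\alpha(k)$ uses $\sigma(X_k)$ and $\sigma(X_0)$ instead. Finally,
$$\beta(k)=E\sup_{\mathcal A}|P(\mathcal A\mid X_s,\,s\le0)-P(\mathcal A)|\ge\alpha(k).$$

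### 1.1 Previous results

**Existence.** A stationary solution exists if $A<1$ (Giraitis, Kokoszka and Leipus [11]). Bougerol and Picard [3] characterized stationarity for finite-order GARCH. Kazakevičius and Leipus [16] treated integrated models with exponentially decaying coefficients, and proved uniqueness under regularity conditions on $(a_j)$.

For FIGARCH, the best existence result I know is due to Douc, Roueff and Soulier [7]. It requires $E[Z\log Z]>-\sum a_j\log a_j$, which holds for FIGARCH$(0,d,0)$ when $d$ is close enough to 1. They list existence in general, the tail index and the memory properties as open problems. Giraitis, Surgailis and Škarnulis [13] characterized the finite-variance solutions of the different equation with $a_0=0$.

**Mixing.** Fryzlewicz and Subba Rao [9] assume $A<1$, $EX^r<\infty$ for some $r>1$, and an $L^1$ smoothness condition on the density of $Z$. They state the rates
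$$\alpha(k),\ \beta(k)=O(k^{4-\delta r/(r+1)}),\qquad\tilde\alpha(k)=O(k^{2-\delta r/(r+1)}).$$
Their general bound on $\alpha$ and $\beta$ is infinite when $\delta\le2$. They leave the true 2-mixing rate open [9, Remark 4.2]. I know of no earlier mixing result for FIGARCH.

### 1.2 New results

Give a path $s=t_0<\dots<t_m=t$ the weight $\prod_{i=1}^mZ_{t_{i-1}}a_{t_i-t_{i-1}}$. Let $G^{(m)}(s,t)$ be the total weight of the $m$-step paths from $s$ to $t$, and let $G=\sum_mG^{(m)}$, with $G(t,t)=1$. Write $G_n=G(0,n)$ and $G_n^{(m)}=G^{(m)}(0,n)$. Thus $G_n$ is the impulse response of (1):
$$G_0=1,\qquad G_n=\sum_{j=1}^na_jZ_{n-j}G_{n-j}.$$
Define, for $p>0$,
$$\Lambda(p)=\sup_{m,n\ge1}\frac1m\log E\big[(G_n^{(m)})^p\big].$$
Also put $u_n=EG_n$, $\sigma^2=\operatorname{Var}Z\in(0,\infty]$ and $B=\sigma^2\sum_{n\ge1}u_n^2$.

**Theorem 1 (FIGARCH and integrated models).** *Let $A=1$.*

*(a) If $0<d<1$, a stationary solution exists if and only if*
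$$E\big[G_n^{1/(1-d)}\big]>1\quad\text{for some }n.$$

*(b) A stationary solution exists whenever $d\ge1/2$. None exists if $B\le1$.*

*(c) For FIGARCH$(0,d,0)$ there is $d_c\in[0,1/2)$, depending on the law of $Z$, such that a stationary solution exists if and only if $d>d_c$. For Gaussian innovations, $1/3<d_c<1/2$.*

*(d) Whenever a stationary solution exists, $\Lambda(p)<0$ for all $p\in(0,1)$.*

**Theorem 2 (general threshold).** *For any $A$, there is no stationary solution if $\Lambda(1/\delta)>0$, and there is a unique one if $\Lambda(1/\delta)<0$. In the latter case,*
$$\kappa:=\sup\{p:\Lambda(p)<0\}\in(1/\delta,\infty]$$
*is the tail index: $EX^p<\infty$ for $0<p<\kappa$, and $P(X>x)=x^{-\kappa+o(1)}$ if $\kappa<\infty$.*

The condition $\Lambda(1/\delta)<0$ covers every model with $A<1$. By Theorem 1(d), it also covers every stationary integrated model. Integrated models have $\kappa=1$, because $EX=1+EX$ forces $EX=\infty$.

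For mixing we assume that $\log Z$ has a density $g$ with
$$\int\big(\sqrt{g(x+h)}-\sqrt{g(x)}\big)^2dx\le Ch^2.\tag{H}$$
Finite Fisher information suffices, so Gaussian and Student innovations are included.

**Theorem 3 (mixing).** *Assume $\Lambda(1/\delta)<0$ and (H), and put*
$$\theta=\delta-\frac12-\frac1{\min(\kappa,2)}.$$

*(a) If $\theta>0$, both $\alpha(k)$ and $\beta(k)$ equal $k^{-\theta\min(\kappa,1)+o(1)}$.*

*(b) If $\theta<0$, then $\alpha(k)=1/4$ for every $k\ge1$.*

*(c) If $EX^2<\infty$, then $\alpha(k)\asymp\beta(k)\asymp k^{1-\delta}$.*

**Theorem 4 (2-mixing and memory).** *Assume $\Lambda(1/\delta)<0$ and (H), and put $\nu=\min(\delta,\delta\kappa-1)$. Then $\tilde\alpha(k)=k^{-\nu+o(1)}$. If $\kappa>1+1/\delta$, then $\tilde\alpha(k)\asymp k^{-\delta}$.*

*If $\psi\in C^1(0,\infty)$, $\psi'>0$, and $\psi(X)$ has all moments, then*
$$\operatorname{Cov}(\psi(X_0),\psi(X_k))=k^{-\nu+o(1)}.$$

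For a stationary FIGARCH process with Gaussian or Student innovations, these results give
$$P(X>x)=x^{-1+o(1)},\qquad\operatorname{Cov}(\log X_0,\log X_k)=k^{-d+o(1)}.$$
The autocovariances are not summable, so the process has long memory. The memory weakens as $d$ increases. The process is $\beta$-mixing for $d>1/2$ and is not $\alpha$-mixing for $d<1/2$.

Mixing can fail even when returns have finite variance. Take Gaussian FIGARCH$(0,d,0)$ with $d_c<d<1/2$ and multiply $a_1,a_2,\dots$ by $z<1$. This adds $p\log z$ to $\Lambda(p)$, so $\kappa\to1$ as $z\to1$. Hence $\theta<0$ for $z$ near 1.

Two boundary cases are not settled here: existence when $A>1$ and $\Lambda(1/\delta)=0$, and mixing when $\theta=0$.

### 1.3 Sources of the method

The variable $G_n$ is the partition function of the *disordered pinning model*. Suppose $\log Z$ has all exponential moments, which excludes Gaussian and Student innovations. Mourrat [17], building on Cheliotis and den Hollander [5], then proved that $\sum_nG_n<\infty$ in the interior of the delocalized phase. The shift of the pinning critical point for $d\ge1/2$ is proved in [6, 10, 2]. Together these results would give the existence statement in Theorem 1(b) for such $Z$ and regularly varying coefficients, although I have not seen this consequence noted. They do not decide the case $d<1/2$, where the integrated model can lie exactly at the critical point.

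The use of fractional moments follows [6, 7], and the non-existence proof in Theorem 2 is the rare-stretch argument of polymer theory. Section 3 adapts the strategy of Junk and Lacoin [15] for directed polymers: detect rare peaks along a size-biased spine, and use a quadratic functional in the manner of Carmona and Hu [4]. Our exponent $1/(1-d)$ is the analogue of their critical moment exponent. No theorem about polymers or pinning is assumed below.

We write $\mathcal F_t=\sigma(Z_s:s\le t)$, $\xi_t=Z_t-1$, $\|Y\|_p=(E|Y|^p)^{1/p}$ and $\varphi(x)=x/(1+x)$. Positive constants $c,C$ may change from line to line.

## 2. Paths and moments

The variable $G(s,t)$ depends only on $Z_s,\dots,Z_{t-1}$. Concatenating paths gives
$$G(r,t)\ge G(r,s)G(s,t),\qquad G^{(m+m')}(r,t)\ge G^{(m)}(r,s)G^{(m')}(s,t),\tag{2}$$
with independent factors on the right. Iterating (1) shows that its smallest $[0,\infty]$-valued solution is
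$$V_t=\sum_{s\le t}G(s,t).$$
A stationary solution therefore exists if and only if this series is a.s. finite. From now on, $V$ and $X=ZV$ denote this minimal solution.

By Hölder's inequality, $\Lambda$ is convex and $\Lambda(p)/p$ is nondecreasing. Also $\Lambda(1)\le\log A$. In particular, $\Lambda$ is finite and continuous on $(0,1)$.

**Lemma 5.** *We have $\Lambda(q)>0$ if and only if $EG_n^q>1$ for some $n$. The set of such $q$ is open. For each such $q$ and all large $x$, there is $\ell\le C\log x$ with $P(G_\ell\ge x)\ge x^{-q}$.*

*Proof.* If $\Lambda(q)\le0$, then $EG_n^q\le n^{q+1}$. By (2), $(EG_n^q)^j\le(jn)^{q+1}$ for all $j$, so $EG_n^q\le1$. The converse follows from $G_n\ge G_n^{(m)}$. Openness follows from Fatou's lemma.

Suppose $EG_n^q>1$. Choose $q'<q$ and a variable $0\le Y\le G_n$ taking finitely many values, with $EY^{q'}>1$. The product of $j$ independent copies of $Y$ takes polynomially many values in $j$, while its $q'$-th moment grows exponentially. For large $j$, some value $v$ therefore has probability greater than $v^{-q'}$, and necessarily $v>1$. By (2), $P(G_{ijn}\ge v^i)\ge v^{-iq'}$ for all $i$. Take $i=\lceil\log x/\log v\rceil$. ∎

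Apply the lemma at sites spaced $\ell+1$ apart, and use $X_s\ge Z_sG(s-\ell,s)$. If $\Lambda(q)>0$, then for any interval $I$ of $N$ sites and large $x\le N^C$,
$$P\Big(\max_{s\in I}X_s\ge x\Big)\ge1-\exp\big(-cNx^{-q}/\log N\big).\tag{3}$$

**Lemma 6.** *If $p>1/\delta$ and $\Lambda(p)<0$, then $\|G_n^{(m)}\|_p\le Ce^{-cm}n^{-\delta}$ for $m,n\ge1$. Consequently $\|G_n\|_p\le C(1+n)^{-\delta}$ and $EX^p<\infty$.*

*Proof.* Put $r=\min(p,1)$ and $\mathcal N(Y)=\|Y\|_p^r$. This functional is subadditive, and it is multiplicative on independent factors. Since $\Lambda(p)<\infty$, we have $\mathcal N(Z)<\infty$. Put $b_m=\sum_n\mathcal N(G_n^{(m)})$. Then $b_m\le b_1^m<\infty$, because $\delta r>1$.

For some $\varepsilon>0$, we have $\mathcal N(G_n^{(m)})\le e^{-2\varepsilon m}$ for all $m,n$. An $m$-step path of length greater than $mL$ has a jump longer than $L$. Cutting at that jump gives
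$$b_m\le mLe^{-2\varepsilon m}+CL^{1-\delta r}\sum_{i+j=m-1}b_ib_j.$$
Take $L=e^{\varepsilon m}$ and let $\lambda=\limsup m^{-1}\log b_m<\infty$. Then
$$\lambda\le\max\{-\varepsilon,\ \lambda-\varepsilon(\delta r-1)\},$$
so $\lambda\le-\varepsilon$.

Finally, every $m$-step path from $0$ to $n$ has a jump of length at least $n/m$. Hence
$$\mathcal N(G_n^{(m)})\le C(m/n)^{\delta r}\sum_{i+j=m-1}b_ib_j\le Ce^{-cm}n^{-\delta r}.$$
Summing over $m$, and then over $n$, gives the other claims. ∎

**Proof of Theorem 2.** Suppose $\Lambda(1/\delta)>0$. Choose $q<1/\delta$ with $\Lambda(q)>0$, and $b\in(\delta,1/q)$. By (3), with probability tending to one some $s\in(-2N,-N]$ has $X_s\ge N^b$. Then $V_0\ge cN^{b-\delta}$. Thus $V_0=\infty$ a.s.

Suppose $\Lambda(1/\delta)<0$. Continuity gives $\kappa>1/\delta$, and Lemma 6 gives existence and the moments. Convexity gives $\Lambda(q)>0$ for every $q>\kappa$, so Lemma 5 gives the lower bound on the tail.

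Let $(X',V')$ be another stationary solution, and put $h'_r=\sum_{s\le0}a_{r-s}X'_s$. Dominated convergence gives $h'_r\to0$ a.s. For $t\ge1$ we have $V'_t=\sum_{r=1}^t(1+h'_r)G(r,t)$. Therefore, for $t>R$,
$$0\le V'_t-V_t\le\sum_{r=1}^Rh'_rG(r,t)+V_t\sup_{r>R}h'_r.$$
For fixed $r$, $G(r,t)\to0$ in probability, since it has the law of a term of the convergent series $V_0$. Hence $V'_t-V_t\to0$ in probability. But $E\varphi(V'_t)-E\varphi(V_t)$ does not depend on $t$, so $V'=V$. ∎

Substituting $Z=1+\xi$ in the path weights gives
$$G(s,t)Z_t=u_{t-s}+\sum_{k\ge1}\ \sum_{s\le t_1<\dots<t_k\le t}u_{t_1-s}\,\xi_{t_1}u_{t_2-t_1}\cdots\xi_{t_k}u_{t-t_k}.\tag{4}$$
The terms are orthogonal when $\sigma^2<\infty$.

**Lemma 7.** *If $B>1$, then $\Lambda(2)>0$. If $EX^2<\infty$, then $\Lambda(2)<0$.*

*Proof.* The first claim is clear if $\sigma^2=\infty$. Otherwise choose $z<1$ with $\sigma^2\sum_{n\ge1}z^nu_n^2>1$. The terms of (4) with $t_1=s$ and $t_k=t$ show that $\sum_nz^nEG_n^2=\infty$. Apply Lemma 5.

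Summing (4) over $s$ recovers the criterion of [12]: $EX^2<\infty$ if and only if $A<1$ and $B<1$. Both inequalities persist when $a_1,a_2,\dots$ are multiplied by some $z>1$. In that model $EG_n^2$ is bounded, and hence at most 1 by (2). Thus $\Lambda(2)+2\log z\le0$. ∎

## 3. Integrated models

In this section $A=1$. Let $\tau=\{0=\tau_0<\tau_1<\cdots\}$ be a renewal process with step law $(a_j)$, so that $u_n=P(n\in\tau)$. Put $U_N=\sum_{n=0}^Nu_n$. Wald's identity, applied to the steps truncated at $N$, gives $U_N\asymp N/E\min(\tau_1,N)$.

In particular, $U_N\asymp N^d$ for $d<1$, and $U_N\ge c\sqrt N$ for $d\ge1/2$. Square summability of $(u_n)$ would force $U_N=o(\sqrt N)$. Therefore
$$d\ge1/2\quad\Longrightarrow\quad B=\infty.\tag{5}$$

### 3.1 Existence

**Proposition 8.** *If $\Lambda(q)>0$ for some $q>1$ with $1-1/q<d$, then $\Lambda(p)<0$ for all $p\in(0,1)$.*

*Proof.* Let $S_m=\sum_nG_n^{(m)}$, so that $ES_m=1$. We construct an exponentially unlikely event that carries almost all of this expectation.

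Fix $\eta$ with $1-1/q<\eta<\min(d,1)$, and put $M=\sum_jj^\eta a_j<\infty$. Take $x$ large and $\ell$ as in Lemma 5. Call $s$ a *peak* if $G(s,s+\ell)\ge x$. The probability $\pi$ of this event satisfies $x^{-q}\le\pi\le1/x$.

Define $P^*$ as follows. Sample $\tau$, and then sample the $Z_t$ independently, with law $zP(Z\in dz)$ on $\tau$ and the original law elsewhere. The pieces of $(\tau,Z)$ on the intervals $[\tau_{i\ell},\tau_{(i+1)\ell})$, $i\ge0$, are i.i.d. Call a piece *successful* if its first point is a peak. Each piece has length at least $\ell$, so it determines its own success. The success probability satisfies
$$\pi^*\ge P^*(\ell\in\tau,\ G_\ell\ge x)=E[G_\ell;\,G_\ell\ge x]\ge x\pi\ge\pi^{1-1/q}.$$

Let $s_1<s_2<\cdots$ be the first points of the successful pieces. Put $g_1=s_1+\ell$ and $g_i=s_i-s_{i-1}$ for $i\ge2$. These variables are independent and at least $\ell$. Each is stochastically at most the total length of the pieces up to and including the first success. Subadditivity of $t\mapsto t^\eta$ and Wald's identity give $E^*g_i^\eta\le\ell M/\pi^*$. With $y=(2\ell M/\pi^*)^{1/\eta}$, Markov's inequality yields
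$$P^*(g_1\cdots g_j>y^j)\le2^{-j}.\tag{6}$$

We have $y\le C(\log(1/\pi))^{1/\eta}\pi^{-(1-1/q)/\eta}$, and $(1-1/q)/\eta<1$. We can therefore fix $\varepsilon>0$, and then $x$, so that
$$\pi y^{1+\varepsilon}\sum_{n\ge1}n^{-1-\varepsilon}\le\tfrac12.$$
Let $\mathcal A_j$ be the event that there are integers $n_1,\dots,n_j\ge\ell$, with product at most $y^j$, such that $n_1+\dots+n_i-\ell$ is a peak for every $i\le j$. These peaks involve disjoint sets of variables. Hence
$$P(\mathcal A_j)\le\pi^j\sum_{n_1,\dots,n_j}\Big(\frac{y^j}{n_1\cdots n_j}\Big)^{1+\varepsilon}\le2^{-j}.$$

Take $j=\lfloor\pi^*m/(2\ell)\rfloor$. Consider the event that the first $\lfloor m/\ell\rfloor$ pieces contain at least $j$ successes and that $g_1\cdots g_j\le y^j$. By (6) and the Chernoff bound, its $P^*$-probability is at least $1-Ce^{-cm}$. It implies $\mathcal A_j$, and it depends only on $\tau$ and $(Z_t)_{t<\tau_m}$.

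The measure $S_m\,dP$ is the law of $Z$ when only the sites $\tau_0,\dots,\tau_{m-1}$ are size-biased. Thus $E[S_m;\mathcal A_j^c]\le Ce^{-cm}$. By Cauchy–Schwarz,
$$ES_m^{1/2}\le P(\mathcal A_j)^{1/2}+E[S_m;\mathcal A_j^c]^{1/2}\le Ce^{-cm}.$$
By (2), $\big(E(G_n^{(m)})^{1/2}\big)^i\le Ce^{-cim}$ for all $i$. Hence $\Lambda(1/2)<0$. Convexity, $\Lambda(1)\le0$ and monotonicity of $\Lambda(p)/p$ give the result. ∎

### 3.2 Non-existence

By time reversal, $X_0$ has the law of $\sum_{n\ge0}G_nZ_n$. Existence of a stationary solution therefore implies
$$\sum_{n\ge0}G_nZ_n<\infty\quad\text{a.s.}\tag{7}$$

**Proposition 9.** *If $B\le1$, then (7) fails.*

*Proof.* Here $\sigma^2<\infty$, and $d<1/2$ by (5). Put $B_N=\sigma^2\sum_{n=1}^Nu_n^2$. For a large fixed integer $L$, Cauchy–Schwarz gives
$$1-B_N\ge\sigma^2\sum_{n>N}u_n^2\ge\frac{\sigma^2(U_{LN}-U_N)^2}{LN}\ge cN^{2d-1}.$$
Let $Y_N=\sum_{N\le s\le t\le2N}G(s,t)Z_t$. Then $EY_N\ge cN^{1+d}$, while (4) gives
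$$\operatorname{Var}Y_N\le\frac{\sigma^2(N+1)U_N^4}{1-B_N}\le CN^{2+2d}.$$
By the Paley–Zygmund inequality, $P(Y_N\ge cN^{1+d})\ge c$. Paths whose first jump lands in $[N,2N]$ give
$$\sum_{t=N}^{2N}G_tZ_t\ge cZ_0N^{-1-d}Y_N.$$
The left side therefore does not tend to zero in probability. ∎

**Proposition 10.** *If $B>1$ and $\Lambda(q)\le0$ for some $q>1$, then (7) fails.*

*Proof.* Consider the nonnegative mean-one martingale
$$W_N=1+\sum_{n=0}^NG_n\xi_n=\sum_{n=0}^NG_nZ_n\sum_{j>N-n}a_j.$$
The equality follows from the recursion for $G_n$. Under (7), dominated convergence gives $W_N\to0$ a.s. It thus suffices to show that $E\sup_NW_N<\infty$.

*Step 1: a maximal bound.* Fix $x>1$ and $L\ge1$, and let $\pi=P(\max_{n\le L}G_n\ge x)$. Restart at the first $n$ with $G_n\ge x$. The event that this time equals $n$ depends only on $Z_0,\dots,Z_{n-1}$, so (2) gives $P(\max_{n\le jL}G_n\ge x^j)\ge\pi^j$. Since $EG_n^q\le1$, we obtain $(\pi x^q)^j\le jL$ for all $j$. Hence $\pi\le x^{-q}$.

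Fix $1<p<\min(q,2)$. We have shown that $\sup_nG_n\in L^p$. Put $f_N(t)=E[G_t\mid\mathcal F_N]$ for $t>N\ge-1$. By Doob's inequality, $F:=\sup_{N,t}f_N(t)$ is in $L^p$. For $N\ge0$,
$$f_{N-1}(N)=G_N,\qquad f_N(t)=f_{N-1}(t)+G_N\xi_Nu_{t-N},\qquad f_N(N+j)\ge a_jG_NZ_N.$$

*Step 2: stopping and truncation.* Since $B>1$, we can choose $z\in(0,1)$ and $M\ge1/\max_{j\ge1}a_j$ such that
$$\rho v>1,\qquad\text{where }\rho=\sum_{n\ge1}z^nu_n^2,\quad v=E(\min(Z,M)-1)^2.$$
For $\lambda\ge2$, let $T=\inf\{N\ge0:\sup_tf_N(t)>\lambda\}$. For $0\le N\le T$, put
$$D_N=\min(G_NZ_N,M\lambda)-G_N,\qquad e_N=-E[D_N\mid\mathcal F_{N-1}]\ge0.$$
For $N<T$ we have $D_N=G_N\xi_N$. For $N\le T$ we have $G_N\le\lambda$, and therefore
$$E[D_N^2\mid\mathcal F_{N-1}]\ge vG_N^2,\qquad|D_N|\le M\min(F,\lambda).$$
Truncation can occur only at time $T$, so
$$E\sum_{N\le T}e_N=E[(G_TZ_T-M\lambda)_+;\,T<\infty]\le ME[F;\,F>\lambda]\le C\lambda^{1-p}.$$

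*Step 3: a quadratic functional.* Put $J_{-1}=\sum_{n\ge1}z^nu_{n-1}^2$ and, for $0\le N\le T$,
$$J_N=\sum_{n\ge1}z^n\big(f_{N-1}(N+n)+D_Nu_n\big)^2\le C\min(F,\lambda)^2.$$
For $N<T$ this equals $\sum_{n\ge1}z^nf_N(N+n)^2$. Expanding the square gives, for $0\le N\le T$,
$$J_N=z^{-1}J_{N-1}-G_N^2+2D_N\sum_{n\ge1}z^nu_nf_{N-1}(N+n)+\rho D_N^2.$$
Consequently,
$$E[J_N-J_{N-1}\mid\mathcal F_{N-1}]\ge(\rho-1/v)E[D_N^2\mid\mathcal F_{N-1}]-C\lambda e_N.$$
Sum up to $\min(T,n)$ and let $n\to\infty$. Since $E\min(F,\lambda)^2\le C\lambda^{2-p}$, we get $E\sum_{N\le T}D_N^2\le C\lambda^{2-p}$.

On $\{T=\infty\}$ we have $W_N\le1+\sum_{n\le N}(D_n+e_n)$. Doob's $L^2$ inequality for this martingale, stopped at $T$, gives
$$P\big(\sup_NW_N>\lambda\big)\le P(F>\lambda)+C\lambda^{-p}\le C\lambda^{-p}.$$
Since $p>1$, the supremum is integrable. ∎

### 3.3 Proof of Theorem 1

If $d<1$ and $\Lambda(1/(1-d))>0$, openness in Lemma 5 provides a $q$ as in Proposition 8. Existence follows from Theorem 2. If instead $\Lambda(1/(1-d))\le0$, Proposition 9 or 10 applies. By Lemma 5, this proves (a).

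If $d\ge1/2$, then $\Lambda(2)>0$ by (5) and Lemma 7. Hence $\Lambda(q)>0$ for some $q\in(1,2)$, and Proposition 8 applies. Together with Proposition 9, this proves (b). Every case of existence has come from Proposition 8, which proves (d).

For (c), let $d<d'<1$ and $F_d(z)=1-(1-z)^d$. Since $F_d=F_{d/d'}\circ F_{d'}$, the two renewal processes can be coupled so that $\tau\subset\tau'$. In the representation
$$G_n=E_\tau\Big[1_{\{n\in\tau\}}\prod_{s=0}^{n-1}Z_s^{1\{s\in\tau\}}\Big],$$
replace the exponent $1\{s\in\tau\}$ by $1\{s\in\tau'\}$, one site at a time. Given the other $Z$'s, each replacement changes an expression $b_0+b_1\xi_s$ into $b_0+b_2\xi_s$ with $b_2\ge b_1\ge0$. This cannot decrease the expectation of a convex function. Finally, enlarge $1_{\{n\in\tau\}}$ to $1_{\{n\in\tau'\}}$.

Thus $\|G_n\|_q$ is nondecreasing in $d$ for each $q\ge1$, and so is $\|G_n\|_{1/(1-d)}$. The set of $d$ satisfying the criterion in (a) is open by Fatou's lemma, and it contains $1/2$. It is therefore $(d_c,1)$ with $d_c<1/2$.

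For Gaussian innovations and $d<1/2$, we have $B=2\big(\Gamma(1-2d)/\Gamma(1-d)^2-1\big)$. This is continuous in $d$ and equals $0.92\ldots$ at $d=1/3$. Hence $d_c>1/3$. ∎

## 4. Proof of Theorem 4

From now on we assume $\Lambda(1/\delta)<0$ and (H). Since $Z_s=X_s/V_s$, we have $\sigma(X_s:s\le t)=\mathcal F_t$. By (H), for measurable $f$ with $|f|\le1$, the function $\bar f(v)=Ef(vZ)$ is $C$-Lipschitz on $[1,\infty)$.

Write $\Delta_sY=E[Y\mid\mathcal F_s]-E[Y\mid\mathcal F_{s-1}]$. For square-integrable functions $Y,Y'$ of the $Z$'s,
$$\operatorname{Cov}(Y,Y')=\sum_sE[\Delta_sY\,\Delta_sY'].\tag{8}$$

**Upper bound.** Let $1/\delta<p<\kappa$ with $p\le1+1/\delta$, and let $|f_1|,|f_2|\le1$. We show that
$$|\operatorname{Cov}(f_1(X_0),f_2(X_k))|\le Ck^{1-\delta p}.\tag{9}$$

If $\kappa\le1$, put $R_k=\sum_{s\le0}G(s,k)$. Then $V_k-R_k\ge1$ is independent of $\mathcal F_0$. The covariance is therefore at most $CE\min(1,R_k)\le CER_k^p$ in absolute value, and Lemma 6 gives (9).

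If $\kappa>1$, then $u_n\le C(1+n)^{-\delta}$. For $s<t$, the part of $V_t$ that depends on $Z_s$ is $V_sG(s,t)$. Hence, with $Y_s=V_s(1+Z_s)$,
$$|\Delta_sf_i(X_t)|\le C\min(1,Y_su_{t-s}).$$
This also holds trivially for $s=t$. Since $\sum_n\min(1,yu_n)\le Cy^{1/\delta}$ for $y\ge1$, (8) and stationarity bound the covariance by
$$CE\big[Y_0^{1/\delta}\min(1,Y_0k^{-\delta})\big]\le CE[Y_0^p]\,k^{1-\delta p}.$$
This proves (9) and the upper bounds on $\tilde\alpha$. For $\psi$, use Davydov's inequality $|\operatorname{Cov}|\le C\tilde\alpha(k)^{1-2/r}\|\psi(X)\|_r^2$ with $r$ large.

**Lower bound.** Take $Y=\psi(X_0)$ and $Y'=\psi(X_k)$ in (8). Given $\mathcal F_{s-1}$, both martingale differences are nondecreasing functions of $Z_s$. Every term of (8) is therefore nonnegative.

Fix $0<z_1<z_2$ with $P(Z\le z_1)>0$ and $P(Z\ge z_2)>0$. For $s<0$ and $t\in\{0,k\}$, let $V_t(z)$ be $V_t$ with $Z_s$ replaced by $z$. Put
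$$I_t=E\big[\psi(Z_tV_t(z_2))-\psi(Z_tV_t(z_1))\mid\mathcal F_{s-1}\big].$$
Writing the conditional covariance with an independent copy of $Z_s$ shows that term $s$ of (8) is at least $cE[I_0I_k]$.

On $\mathcal E=\{G(s-\ell,s)\ge x\}\in\mathcal F_{s-1}$, we have $V_t(z_2)-V_t(z_1)\ge(z_2-z_1)xa_{t-s}$. Hence on $\mathcal E$, for every $v>1$,
$$I_t\ge c_v\min(1,xa_{t-s})\,P(V_t(z_1)\le v\mid\mathcal F_{s-1}).$$

The contribution to $V_t(z_1)$ of paths avoiding $[s-\ell,s]$ is independent of $\mathcal E$ and is at most $V_t$. The other paths contribute at most $\sum_{r=s-\ell}^sV_rG(r,t)$, evaluated at $Z_s=z_1$. For $1/\delta<p<\kappa$, Lemma 6 and monotonicity in $Z_s$ show that this exceeds 1 with probability at most $C(\ell+1)^{p+1}|s|^{-\delta p}$. Suppose that
$$C(\ell+1)^{p+1}|s|^{-\delta p}\le P(\mathcal E)/16.\tag{10}$$
Then a fixed large $v$ gives $P(V_t(z_1)>v\mid\mathcal E)\le1/8$ for both values of $t$. By Markov's inequality, both conditional probabilities in the bound on $I_t$ are at least $1/2$ on at least half of $\mathcal E$. Term $s$ is then at least
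$$cP(\mathcal E)\min(1,xa_{-s})\min(1,xa_{k-s}).$$

First take $\ell=0$, $x=1$ and one fixed $s$ with $|s|$ large. This gives $\operatorname{Cov}\ge ck^{-\delta}$.

Next, if $\kappa<\infty$, take $x=k^{\delta-\varepsilon}$ and $p<\kappa<q$ with $\delta p>(\delta-\varepsilon)q$. Choose $\ell$ from Lemma 5. For large $k$, (10) holds for all $s\in(-2k,-k]$. Summing gives $\operatorname{Cov}\ge ck^{1-(\delta-\varepsilon)q-2\varepsilon}$. Let $q\downarrow\kappa$ and $\varepsilon\downarrow0$.

The bounded choice $\psi=\varphi$ gives the lower bounds on $\tilde\alpha$. ∎

## 5. Upper bounds in Theorem 3

Call $p$ *admissible* if $1/\delta<p\le2$, $\Lambda(p)<0$, and $p>1$ in the case $\kappa>1$. Admissible exponents come arbitrarily close to $\min(\kappa,2)$. By Lemma 7, $p=2$ is admissible when $EX^2<\infty$. Put $\theta_p=\delta-1/2-1/p$.

Let $\mu=EX$ if $\kappa>1$, and $\mu=0$ otherwise. The past acts on the future through
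$$h_t=\sum_{s\le0}a_{t-s}(X_s-\mu),\qquad t\ge1.$$
Write $|h|_K=\big(\sum_{K\le t<2K}h_t^2\big)^{1/2}$.

**Lemma 11.** *For admissible $p$, $\big\||h|_K\big\|_p\le CK^{-\theta_p}$.*

*Proof.* The vector $(a_{t-s})_{K\le t<2K}$ has Euclidean norm at most $C\sqrt K(K+|s|)^{-\delta}$. For $p\le1$, subadditivity gives
$$E|h|_K^p\le CK^{p/2}\sum_{s\le0}(K+|s|)^{-\delta p}\le CK^{-p\theta_p}.$$

For $p>1$ we have $EX<\infty$, so $A<1$. Inverting (1) gives $X_s-\mu=\sum_{r\le s}u_{s-r}V_r\xi_r$. Thus $h_t=\sum_{r\le0}w_{t,r}V_r\xi_r$, where
$$0\le w_{t,r}=\sum_{s=r}^0u_{s-r}a_{t-s}\le u_{t-r}\le C(t-r)^{-\delta}.$$
The von Bahr–Esseen inequality states that $E|\sum D_r|^p\le C_p\sum E|D_r|^p$ for Hilbert-valued martingale differences and $1\le p\le2$. It gives the same bound. ∎

The next lemma is a variant of the Hellinger-process bounds in [14, Chapter V].

**Lemma 12.** *Let $\mathsf P,\mathsf Q$ be laws on real sequences, with conditional densities $p_t,q_t$ for coordinate $t$ given the earlier ones. Put $H_t^2=\int(\sqrt{p_t}-\sqrt{q_t})^2$ and $H^2=\sum_tH_t^2$. Then $d_{TV}(\mathsf P,\mathsf Q)\le CE_{\mathsf P}\min(1,H)$.*

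*Proof.* Work under $\mathsf P$. Put $\zeta_t=\sqrt{q_t/p_t}$ and $Y_n=\prod_{t\le n}\zeta_t$. Given the past, $\zeta_t-1$ has mean $-H_t^2/2$ and second moment at most $H_t^2$.

Let $T$ be the first $n\ge0$ with $Y_n>2$ or $\sum_{t\le n+1}H_t^2>1$. Up to time $T$, the total drift of $Y$ and the predictable variation of its martingale part $M$ are both at most $4\min(1,H^2)$. The standard inequality $E\sup|M|\le3E\langle M\rangle_\infty^{1/2}$ gives
$$E\sup_{n\le T}|Y_n-1|\le CE\min(1,H).$$
Moreover, $(1-Y_n)_+\le\sup_{i\le T}|Y_i-1|+1_{\{H>1\}}$. The total variation distance on the first $n$ coordinates is $E(1-Y_n^2)_+\le2E(1-Y_n)_+$. Let $n\to\infty$. ∎

Let $(X',V')$ solve (1) for $t\ge1$, with the same $Z_t$ and with $X'_s=\mu$ for $s\le0$. This process is independent of $\mathcal F_0$, and $V_t-V'_t=\sum_{r=1}^th_rG(r,t)$. Let $\mathsf P,\mathsf Q$ be the conditional laws of $(X_t)_{t\ge k}$ and $(X'_t)_{t\ge k}$ given $\mathcal F_{k-1}$. Convexity and the triangle inequality give $\beta(k)\le2E\,d_{TV}(\mathsf P,\mathsf Q)$.

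Along a common trajectory from time $k$ onward, the two volatilities at time $t$ differ by
$$\Big|\sum_{s<k}a_{t-s}(X_s-X'_s)\Big|\le|h_t|+\sum_{s=1}^{t-1}a_{t-s}Z_s|V_s-V'_s|\le R_t:=\sum_{r=1}^t|h_r|G(r,t).$$
By (H) and $\min(1,|\log(1-y)|)\le2|y|$, we have $H_t\le CR_t/V_t$. Hence
$$\beta(k)\le CE\min\Big\{1,\Big(\sum_{t\ge k}R_t^2/V_t^2\Big)^{1/2}\Big\}.\tag{11}$$
Assume $\theta>0$, and take an admissible $p$ with $\theta_p>0$.

**Case $\kappa>1$.** Split $R_t=R'_t+R''_t$ according to whether $r>k/2$ or $r\le k/2$. Cauchy–Schwarz gives $(R'_t)^2\le V_t\sum_{k/2<r\le t}h_r^2G(r,t)$. Since $V_t\ge1$ and $\sum u_n<\infty$,
$$E\Big[\sum_{t\ge k}(R'_t/V_t)^2\,\Big|\,\mathcal F_0\Big]\le C\sum_{r>k/2}h_r^2.$$
By Jensen's inequality and Lemma 11, summed over dyadic blocks, $R'$ contributes at most $Ck^{-\theta_p}$ to (11). Since $p\le2$, the contribution of $R''$ is at most
$$C\sum_{r\le k/2}E|h_r|\Big(\sum_{t\ge k}EG(r,t)^p\Big)^{1/p}\le Ck^{1/p-\delta}\sqrt k\,E\Big(\sum_{r\ge1}h_r^2\Big)^{1/2}\le Ck^{-\theta_p}.$$
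Thus $\beta(k)\le Ck^{-\theta_p}$.

**Case $\kappa\le1$.** Now $R_t=\sum_{s\le0}G(s,t)$. Fix $t\in[K,2K)$ and put $L=\log^2K$. By Lemma 6, the paths with more than $L$ steps have total weight with $p$-th moment at most $Ce^{-cL}$.

Every other path has a jump $r\to r'$ with $r'-r\ge(t-s)/L\ge(K+|r|)/(3L)$. Cutting at that jump bounds their total weight by
$$CL^\delta V_t\sum_{r<2K}X_r(K+|r|)^{-\delta}.$$
Consequently,
$$E\Big(\sum_{K\le t<2K}R_t^2/V_t^2\Big)^{p/2}\le CL^{\delta p}K^{-p\theta_p}.$$
Use $\min(1,y)\le y^p$ in (11) and sum over dyadic blocks. This gives $\beta(k)\le C(\log k)^{2\delta}k^{-p\theta_p}$.

Letting $p\uparrow\min(\kappa,2)$ proves the upper bound in Theorem 3(a). Taking $p=2$ proves the upper bound in (c).

## 6. Lower bounds in Theorem 3

We build a statistic of the future that detects $h$. The variable
$$\tilde V_t=V_t-h_t=1+\sum_{s=1}^{t-1}a_{t-s}X_s+\mu\sum_{s\le0}a_{t-s}\ge1$$
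is a function of $X_1,\dots,X_{t-1}$. Define
$$S=\sum_{K\le t<2K}\big(\varphi(X_t/\tilde V_t)-E\varphi(Z)\big).$$
For $y>-1$, put $\chi(y)=E\varphi((1+y)Z)-E\varphi(Z)$. Differentiation shows that
$$|\chi(y)|\le|y|,\qquad|\chi(y)-\chi'(0)y|\le C|y|\min(1,|y|),$$
and that $\chi(y)\ge c\min(1,y)$ for $y\ge0$. We have
$$S=M+D,\qquad D=\sum_{K\le t<2K}\chi(h_t/\tilde V_t),\qquad|D|\le\sqrt K\,|h|_K,$$
where $M$ is a sum of $K$ martingale differences bounded by 1.

**Lemma 13.** *There are numbers $c_K\in[c,1]$ and $\eta>0$ such that $L=c_K\sum_{K\le t<2K}h_t$ satisfies*
$$|D-L|\le\sqrt K\,|h|_K\,\varepsilon_K,\qquad0\le\varepsilon_K\le C,\qquad E\varepsilon_K^2\le CK^{-\eta}.$$

*Proof.* Put $V_t^\circ=\sum_{t-\sqrt K\le s\le t}G(s,t)$ and $c_K=\chi'(0)E[1/V_t^\circ]$. Then
$$|\chi(h_t/\tilde V_t)-\chi'(0)h_t/V_t^\circ|\le C|h_t|\min(1,|h_t|+V_t-V_t^\circ).$$
Fix $p_0\in(1/\delta,\min(\kappa,1))$. By subadditivity and Lemma 6, the last minimum has second moment at most $CK^{(1-\delta p_0)/2}$. Cauchy–Schwarz bounds the sum of these errors as required.

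It remains to treat $\sum_th_t\big(1/V_t^\circ-E[1/V_t^\circ]\big)$. Its absolute value is at most $\sqrt K|h|_K$. For $K\ge4$, the $V_t^\circ$ are independent of $\mathcal F_0$ and have dependence range at most $\sqrt K$. The conditional second moment of this sum given $\mathcal F_0$ is therefore at most $C\sqrt K|h|_K^2$. ∎

Up to an additive constant, $L=\sum_{s\le0}\lambda_sX_s$ with $\lambda_s\ge0$. Moreover, $\lambda_s\ge cK^{1-\delta}$ for $-2K<s\le0$ and large $K$. Such sums cannot concentrate.

**Lemma 14.** *Let $0<b<1/\min(\kappa,2)$. Let $Y=\sum_s\lambda_sX_s$ be a.s. finite, with all $\lambda_s\ge0$ and with $\lambda_s\ge\lambda>0$ on $K$ consecutive sites. Then $\sup_yP(|Y-y|\le\lambda K^b)\to0$ as $K\to\infty$, uniformly over such $Y$.*

*Proof.* If $\kappa<2$, choose $q>\kappa$ with $bq<1$, put $x=K^b$, and take $\ell$ from Lemma 5. If $\kappa\ge2$, put $x=1$ and $\ell=0$.

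Among the $K$ sites, select $\lfloor K/(\ell+1)\rfloor$ spaced $\ell+1$ apart. At each selected site $s$, generate $Z_s$ by using a fair coin to choose between two independent copies of $Z$. Call $s$ *good* if $G(s-\ell,s)\ge x$ and the two copies differ by at least $c_0$, a small fixed constant. The number $n$ of good sites is binomial. Its mean is at least $cK^{1-bq}/\log K$ in the first case and at least $cK$ in the second.

Condition on everything except the coins at good sites. Switching one of these from the lower to the higher value increases $Y$ by at least $c_0\lambda x$, whatever the other coins are. The configurations with $|Y-y|\le\lambda K^b$ therefore contain no chain with more than $1+2K^b/(c_0x)$ members.

By Erdős's extension of Sperner's theorem [8], a family of subsets of an $n$-set whose chains have at most $r$ members has size at most $r\binom n{\lfloor n/2\rfloor}$. The conditional probability is thus at most $C(1+K^b/x)/\sqrt{n+1}$. This tends to zero in probability in both cases. ∎

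### 6.1 The case $\theta<0$

Here $\kappa<2$. Choose $b\in(\delta-1/2,1/\kappa)$ and an admissible $p$ with $1/p-b<\eta/2$. Fix $k\ge0$, and let $L'$ be $L$ with the terms $-k<s\le0$ removed. As $K\to\infty$, Lemmas 11 and 13 give
$$S-L'=O_P\big(\sqrt K+K^{1-\delta+1/p-\eta/2}+K^{1-\delta}\big)=o_P(K^{1-\delta+b}).$$
Let $y$ be a median of $L'$. By Lemma 14, $P(L'>y)\to1/2$, and the events $\{L'>y\}$ and $\{S>y\}$ differ with probability tending to zero. The first is in $\mathcal F_{-k}$ and the second is in $\sigma(X_t:t\ge1)$. Hence $\alpha(k+1)$ takes its maximal value $1/4$. This proves (b).

### 6.2 The case $\theta>0$, $\kappa>1$

Take $K=k$. Choose $b<1/\min(\kappa,2)$ and an admissible $p$, both so close to their limiting values that
$$1/p-b<\eta(1-1/p),\qquad p\theta_p>\delta-1/2-b.\tag{12}$$
The second inequality is attainable because $\theta\min(\kappa,2)>\theta$. By Hölder's inequality and Lemmas 11 and 13,
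$$E|D-L|\le Ck^{1-\delta+1/p-\eta(1-1/p)}=o(k^{1-\delta+b}).$$

By (1), each $E[X_s\mid\mathcal F_{-k}]$ is affine in $(X_r)_{r\le-k}$ with nonnegative coefficients. Lemma 14 therefore applies to $E[L\mid\mathcal F_{-k}]$, with $\lambda=ck^{1-\delta}$. Since $E[M\mid\mathcal F_0]=0$,
$$E\big|E[S\mid\mathcal F_{-k}]-ES\big|\ge ck^{1-\delta+b}.$$

The left side is the covariance of $S$ with an $\mathcal F_{-k}$-measurable sign. Truncating $S$ at $\pm y$, where $y=\sqrt k\log k$, bounds it by $4y\alpha(k)+2E(|S|-y)_+$. Moreover,
$$E(|S|-y)_+\le E(|M|-y/2)_++(y/2)^{1-p}E|D|^p\le Ck^{1/2-p\theta_p},$$
where the term in $M$ is negligible by Azuma's inequality. By (12), this is $o(k^{1-\delta+b})$. Hence $\alpha(k)\ge ck^{1/2-\delta+b}/\log k$. Let $b\uparrow1/\min(\kappa,2)$.

### 6.3 The case $\theta>0$, $\kappa\le1$

Take $K=k$. Choose an admissible $p$ and $q>\kappa$ with $\theta_p>0$ and $\delta p>(\delta-1/2)q$. Let
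$$\mathcal B=\Big\{\max_{-2k<s\le-k}X_s\ge k^{\delta-1/2}\log k\Big\},\qquad\mathcal A=\big\{S\ge\sqrt{k\log k}\big\}.$$
By (3), $P(\mathcal B)\ge k^{1-(\delta-1/2)q-o(1)}$. By Lemma 11, $S=O_P(\sqrt k)$, so $P(\mathcal A)\to0$.

For $t\in[k,2k)$, the variable $V_t-R_t=\sum_{s=1}^tG(s,t)$ is independent of $\mathcal B$. Also $P(R_t>1)\le Ck^{1-\delta p}=o(P(\mathcal B))$. A fixed large $v$ therefore gives $P(V_t>v\mid\mathcal B)\le1/8$ for all these $t$. With conditional probability at least $3/4$, at least half of them satisfy $\tilde V_t\le V_t\le v$.

On $\mathcal B$, each of these $h_t$ is at least $ck^{-1/2}\log k$. Thus $D\ge c\sqrt k\log k$ with conditional probability at least $3/4$. Since $E[M^2\mid\mathcal B]\le k$, we obtain $\liminf P(\mathcal A\mid\mathcal B)\ge3/4$. Hence $\alpha(k)\ge P(\mathcal B)/2$ for large $k$. Letting $q\downarrow\kappa$ gives the exponent $1-(\delta-1/2)\kappa=-\kappa\theta$. This completes (a).

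### 6.4 Exact order when $EX^2<\infty$

Put $T=k^{-1/2}\sum_{k\le t<2k}(\varphi(X_t)-E\varphi(X_t))$. Since $\kappa\ge2>1+1/\delta$, Theorem 4 gives $ET^2\le C$.

Let $N$ count the sites $s\in(-k,0]$ at which $Z_s$ exceeds its median. The events $\mathcal B_-=\{N\le k/2\}$ and $\mathcal B_+=\{N\ge k/2+\sqrt k\}$ have probabilities bounded away from zero for large $k$.

Given $N$, the set of these sites is uniformly distributed. We can therefore couple $Z^\pm\sim P(\cdot\mid\mathcal B_\pm)$ using nested sets. The two sequences agree except at $\sqrt k$ or more sites, where they are drawn independently from the upper and lower halves of the law of $Z$.

Then $Z^+\ge Z^-$, so $T^+\ge T^-$. With probability tending to one, $\sum_s(Z_s^+-Z_s^-)\ge c\sqrt k$. Since $X_s^+-X_s^-\ge Z_s^+-Z_s^-$, this gives $V_t^+-V_t^-\ge ck^{1/2-\delta}$ for all $t\in[k,2k)$.

We have $P(\cdot\mid\mathcal B_-)\le2P$. For a fixed large $v$, the following therefore hold together with probability at least $1/2$:

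- $|T^-|\le v$;
- at least half of the $t\in[k,2k)$ have $Z_t\ge1/v$ and $X_t^-\le v$.

On the intersection of these events, $\arctan T^+-\arctan T^-\ge ck^{1-\delta}$. Consequently,
$$ck^{1-\delta}\le E[\arctan T\mid\mathcal B_+]-E[\arctan T\mid\mathcal B_-]\le C\alpha(k).$$
This proves (c) and completes the proof of Theorem 3. ∎

## References

1. R. Baillie, T. Bollerslev, H. Mikkelsen. Fractionally integrated generalized autoregressive conditional heteroskedasticity. *J. Econometrics* 74 (1996).
2. Q. Berger, H. Lacoin. Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift. arXiv:1503.07315.
3. P. Bougerol, N. Picard. Stationarity of GARCH processes and of some nonnegative time series. *J. Econometrics* 52 (1992).
4. P. Carmona, Y. Hu. Strong disorder implies strong localization for directed polymers in a random environment. *ALEA* 2 (2006).
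5. D. Cheliotis, F. den Hollander. Variational characterization of the critical curve for pinning of random polymers. *Ann. Probab.* 41 (2013).
6. B. Derrida, G. Giacomin, H. Lacoin, F. Toninelli. Fractional moment bounds and disorder relevance for pinning models. *Comm. Math. Phys.* 287 (2009).
7. R. Douc, F. Roueff, P. Soulier. On the existence of some ARCH(∞) processes. *Stochastic Process. Appl.* 118 (2008).
8. P. Erdős. On a lemma of Littlewood and Offord. *Bull. Amer. Math. Soc.* 51 (1945).
9. P. Fryzlewicz, S. Subba Rao. Mixing properties of ARCH and time-varying ARCH processes. *Bernoulli* 17 (2011).
10. G. Giacomin, H. Lacoin, F. Toninelli. Marginal relevance of disorder for pinning models. *Comm. Pure Appl. Math.* 63 (2010).
11. L. Giraitis, P. Kokoszka, R. Leipus. Stationary ARCH models: dependence structure and central limit theorem. *Econometric Theory* 16 (2000).
12. L. Giraitis, D. Surgailis. ARCH-type bilinear models with double long memory. *Stochastic Process. Appl.* 100 (2002).
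13. L. Giraitis, D. Surgailis, A. Škarnulis. Stationary integrated ARCH(∞) and AR(∞) processes with finite variance. *Econometric Theory* 34 (2018).
14. J. Jacod, A. Shiryaev. *Limit Theorems for Stochastic Processes*, 2nd ed. Springer, 2003.
15. S. Junk, H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers, arXiv:2402.02562; and Coincidence of critical points for directed polymers for general environments and random walks, arXiv:2502.04113.
16. V. Kazakevičius, R. Leipus. On stationarity in the ARCH(∞) model, *Econometric Theory* 18 (2002); and A new theorem on the existence of invariant distributions with applications to ARCH processes, *J. Appl. Probab.* 40 (2003).
17. J.-C. Mourrat. On the delocalized phase of the random pinning model. arXiv:1010.4671.
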